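\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\CP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ve}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Ramanujan Problem for Exceptional Groups]{On the Ramanujan Problem for Cusp Forms on Exceptional Groups}
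\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, 22E55; Secondary 11F30, 11F72}
\keywords{Generalized Ramanujan problem, exceptional groups, Arthur packets, Fourier coefficients, endoscopy}

\begin{abstract}
Sarnak's generalized Ramanujan problem asks how far the local components of cusp forms can be from tempered. We obtain sharp answers at the unramified places for split groups of type $E_8$, $E_6$ and $F_4$, whose discrete spectrum has not been classified. For $E_8$ over $\BQ$, or any number field with a real place, the adjoint eigenvalues of the Satake parameters of cusp forms have absolute value at most $q^{11}$, and the spherical functions lie in $L^{23/7+\epsilon}$. Both bounds are attained by a lifting of modular forms analogous to Ikeda's, which does not exist over totally imaginary fields. For $E_6$ over every number field, and $F_4$ over totally imaginary fields, we find the exact norm of every non-negative spherical Hecke operator on the cuspidal spectrum.
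\end{abstract}
\maketitle

\section{Introduction}

Fix a number field $F$, with adele ring $\BA$, and a split semisimple group $G$ over $F$. According to Arthur's conjectures, the discrete spectrum of $G$ is a union of packets indexed by parameters $\psi:L_F\times\SL_2(\BC)\to\wh G$. At almost every place $v$, the members of a packet have the Satake parameter
\begin{equation}\label{sat}
\psi\bigl(\mathrm{Fr}_v,\mathrm{diag}(q_v^{1/2},q_v^{-1/2})\bigr).
\end{equation}
A large $\SL_2$ thus means a large failure of temperedness. The generalized Ramanujan problem of Sarnak (\cite{Sar05}) asks which local components occur in cusp forms. It is therefore tied to a second question: which packets have cuspidal members?

Non-tempered cusp forms on $\Sp_4$ go back to Saito, Kurokawa, and Howe and Piatetski-Shapiro (\cite{HPS79}). Ikeda (\cite{Ik01}) lifted elliptic modular forms to cusp forms on $\Sp_{4e}$ for every $e$. Jiang and Liu (\cite{JL16}) studied both questions for $\Sp_{2n}$. They compared a lower bound for the Fourier coefficients of a cusp form with an upper bound imposed by its Arthur parameter. They found that the answer depends on $F$: if $F$ is totally imaginary and $n\geq5$, the packets of Ikeda type have no cuspidal members.

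The purpose of this paper is to obtain sharp results for exceptional groups, where the classification of \cite{Ar13} has no known counterpart. For $G_2$, the largest exponents of infinite-dimensional unramified unitary representations (\cite{Mu97}) occur in the cusp forms of Gan, Gurevich and Jiang (\cite{GGJ02}). For the larger groups, the unramified unitary dual is known (see \cite{BC09}), and Miller (\cite{Mi13}) realized its basic non-tempered points in the residual spectrum. Kim and Yamauchi (\cite{KY16}) constructed an Ikeda lift for the Hermitian form of $E_7$. To our knowledge, no sharp bound for the cuspidal spectrum over a number field was known for any split exceptional group other than $G_2$.

We measure an unramified representation $\pi_v$ by two numbers. The first, $\theta(\pi_v)$, is defined by letting $q_v^{\theta(\pi_v)}$ be the largest absolute value of an eigenvalue of the Satake parameter on the Lie algebra of $\wh G$. The second, $p(\pi_v)$, is the infimum of the $p\geq2$ for which the spherical function of $\pi_v$ lies in $L^p$. Our main results, Theorems \ref{mainE8} and \ref{mainE6}, give their maxima over the cuspidal representations of the split adjoint group that are unramified at $v$. For every finite place $v$, these are
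$$
\begin{array}{c|c|c|c}
G&F&\max\theta&\max p\\ \hline
E_8&\text{with a real place}&11&23/7\\
E_6&\text{arbitrary}&3&14/5\\
F_4&\text{totally imaginary}&3&14/5
\end{array}
$$
For comparison, the minimal representation of $E_8$, which is residual, has $\theta=23$ and $p=29/3$. In the last two rows we determine more, namely the convex hull of the real parts of all cuspidal Satake parameters. This gives the exact norm of each non-negative spherical Hecke operator on the cuspidal spectrum.

The extremal cusp forms on $E_8$ are lifts from $\PGL_2$, with an $\SL_2$ of type $D_7$. Over $\BQ$, every newform with trivial character, weight at least $26$, and square-free level divisible by at least two primes has such a lift (Theorem \ref{liftE8}). Over a totally imaginary field these packets have no cuspidal members (Theorem \ref{noD7}). So the phenomenon found by Jiang and Liu recurs on $E_8$. The extremal cusp forms on $E_6$ and $F_4$ are attached to cyclic cubic extensions (Theorem \ref{liftE6}).

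Our upper bounds follow the strategy of \cite{JL16}. The global input is a theorem of Gomez, Gourevitch and Sahi (\cite{GGS21}); its bearing on small representations of exceptional groups is also discussed in \cite{BKP20}. In place of Arthur parameters we use a convexity argument. It combines the Dirac inequality of Barbasch, Ciubotaru and Trapa (\cite{BCT12}) with the deformation of complementary series, as in \cite{BC09}. The cusp forms are obtained by endoscopic transfer, in the tradition of \cite{LL79}, using the familiar device of isolating one endoscopic group by a local test function.

We do not treat $E_7$. We also do not determine the sharp bounds for $E_8$ over totally imaginary fields, or for $F_4$ over fields with a real place. Theorem \ref{liftE8}, and with it the sharpness for $E_8$, uses \cite{Ar13} for $\SO_{16}$. Like that work, it relies on the twisted weighted fundamental lemma. No other result of the paper uses \cite{Ar13}.

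Section 2 collects the facts on Fourier coefficients and unitary representations, and Section 3 proves the upper bounds. Section 4 compares two simple trace formulas. The cusp forms are constructed in Sections 5 and 6, and the main theorems are deduced in Section 7.

\section{Fourier Coefficients and Satake Parameters}

\subsection{Notation}
From now on $G$ is split and adjoint, of type $F_4$, $E_6$ or $E_8$, with split maximal torus $T$ and Weyl group $W$. The group $\wh G$ is simply connected, so its semisimple elements have connected centralizers. Simple roots are numbered as in Bourbaki. We give $\mathfrak a=X_*(\wh T)\otimes\BR$ the invariant inner product in which the shortest coroots have squared length $2$. Let $\rho\in\mathfrak a$ be the half-sum of the positive coroots, and let $\CP(\nu)$ be the convex hull of $W\nu$.

Let $v$ be a finite place, with uniformizer $\varpi$, and put $q=q_v$. An element $t\in\wh T$ defines the character $\lambda(\varpi)\mapsto\lambda(t)$ of $T(F_v)$. Let $L(t)$ be the unramified representation with Satake parameter $t$. Write $t=t_cq^\nu$ with $t_c$ compact and $\nu\in\mathfrak a$. We call $\nu=\nu(L(t))$ the \emph{real part}; it is defined up to $W$. Induction and Jacquet functors are normalized, so the trivial representation has Jacquet module $q^\rho$.

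Call $t$ \emph{regular} if its stabilizer in $W$ is trivial. We use Rodier's description of the corresponding principal series (\cite{Ro81}).

\begin{enumerate}
\item[(R)] Let $t$ be regular and let $\Sigma$ be the set of roots with $\alpha(t)=q$. The constituents of the principal series are indexed by the subsets $J\subset\Sigma$. The constituent indexed by $J$ has Jacquet module $\bigoplus wt$, summed over the $w$ with $\{\alpha\in\Sigma:w\alpha>0\}=J$. For $J=\Sigma$ it is $L(t)$. For $J=\emptyset$ it is square-integrable if $\Sigma$ has full rank.
\end{enumerate}

For a nilpotent $e\in\wh\fg$, let $\nu_e\in\mathfrak a$ be half of a neutral element, and write $e\leq e'$ for the closure order. We use the tables of weighted diagrams, dimensions, centralizers and closure relations in \cite[Chapter 13]{Ca85}. Define $e_0$, $\nu_0=\nu_{e_0}$ and $d_0$ as follows:
$$
\begin{array}{c|c|c|c|c}
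G&e_0&\text{diagram of }2\nu_0&\|\nu_0\|^2&d_0\\ \hline
F_4&F_4(a_3)&0200&6&30\\
E_6&D_4(a_1)&000200&6&52\\
E_8&E_8(a_5)&20020020&92&154
\end{array}
$$
Then
\begin{equation}\label{order}
\|\nu_e\|\leq\|\nu_0\|\ \Longleftrightarrow\ e\leq e_0\ \Longrightarrow\ \nu_e\in\CP(\nu_0).
\end{equation}
The equivalence is read from the tables. The implication holds because the largest eigenvalue of $2\nu_e$ in any representation is the largest $j$ such that $e^j\neq0$ there.

For $E_8$ we identify roots with coroots, and use an orthonormal basis $\ve_0,\dots,\ve_7$. The roots are the $\pm\ve_i\pm\ve_j$, which form a subsystem $D_8$, and the $\frac12\sum\pm\ve_i$ with an even number of minus signs. Put
$$
\omega=2\ve_7,\qquad \rho_7=\sum_{j=1}^6j\ve_j .
$$
Thus $\omega$ is the first fundamental coweight. The roots orthogonal to it form a Levi subsystem $D_7$ with half-sum $\rho_7$, and $\rho=\rho_7+23\ve_7$.

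\subsection{Fourier coefficients attached to nilpotent orbits}
Let $x\in\fg(F)$ be nilpotent. Complete it to an $\mathfrak{sl}_2$-triple with $[h,x]=-2x$, and let $\fg_i$ be the eigenspaces of $h$. The Killing form and a non-trivial character of $F\backslash\BA$ attach to $x$ a character of $\exp\fg_{\geq2}(\BA)$. Integration against it gives the \emph{Fourier coefficient attached to $x$}. One calls $x$ \emph{$F$-distinguished} if no non-trivial $F$-split torus of $G$ fixes it.

\begin{thm}[{\cite[Section 8]{GGS21}}]\label{ggs}
Every cuspidal automorphic representation of $G(\BA)$ has a non-zero Fourier coefficient attached to some $F$-distinguished nilpotent element.
\end{thm}

For a representation $\sigma$ of finite length of a reductive $p$-adic group, let $\sigma_x$ be the corresponding twisted Jacquet module. Let $d(\sigma)$ be the largest dimension of the orbit of an $x$ with $\sigma_x\neq0$. By exactness, $d$ does not increase on passing to a subquotient. The following facts are due to M{\oe}glin and Waldspurger (\cite{MW87}), and to Varma (\cite{Va14}) in residual characteristic $2$. See also \cite{GGS21} for the third.

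\begin{enumerate}
\item[(W1)] If $P=MN$ is parabolic, then $d(\Ind_P\sigma)=d(\sigma)+2\dim N$.
\item[(W2)] If $\chi$ is a character of $M$ and $(\Ind_P\chi)_x\neq0$, then the geometric orbit of $x$ meets $\fn$.
\item[(W3)] Suppose that $\sigma_x\neq0$ and that the orbit of $x$ has dimension $d(\sigma)$. Let $\mu$ be a rational cocharacter fixing the triple of $x$, with parabolic subgroup $Q$. Then $(r_Q\sigma)_x\neq0$.
\end{enumerate}

Here (W3) is the non-vanishing of the degenerate Whittaker quotient for the pair $(h+n\mu,x)$, with $n$ large.

\begin{prop}\label{dist}
If $G=F_4$, assume that $F$ is totally imaginary. Then the orbit of an $F$-distinguished nilpotent element has dimension greater than $d_0$. If $G=E_8$ and $F$ is totally imaginary, it has dimension greater than $156$.
\end{prop}

\begin{proof}
After conjugation by $G(F)$, we may take $h$ dominant in the Lie algebra of $T$. Then $x$ lies in the open orbit of the split Levi subgroup $G_0=Z_G(h)$ on $\fg_{-2}$. We go through the non-zero orbits of dimension at most $30$, $52$ and $156$ respectively.

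In the following cases the weights of $T$ on $\fg_{-2}$ do not have full rank, so a non-trivial subtorus of $T$ fixes $x$:
\begin{gather*}
F_4:\ A_1,\ A_1+\tilde A_1;\qquad E_8:\ A_1,\ 3A_1,\ A_2+3A_1;\\
E_6:\ A_1,\ 2A_1,\ 3A_1,\ A_2+2A_1,\ A_3.
\end{gather*}
In the next cases $x$ is $G_0(F)$-conjugate to a sum of at most $n$ root vectors. As $n$ is smaller than the rank, $x$ is again not $F$-distinguished.
$$
\begin{array}{c|c|c|c|c}
G&\text{orbit}&\text{type of }G_0&\fg_{-2}&n\\ \hline
F_4&\tilde A_1&B_3&7&2\\
E_6&A_2+A_1&A_3&4+4^*+1&3\\
E_8&2A_1&D_7&14&2\\
E_8&4A_1&A_7&\wedge^28&4\\
E_8&A_2+2A_1&D_5+A_2&10\otimes3&6\\
E_8&A_3&D_6&12+1&3\\ \hline
F_4&\tilde A_2&B_3&8&2\\
E_6&2A_2&D_4&8_s+8_c&4\\ \hline
E_6&A_2&A_5&20&5\\
E_8&A_2&E_7&56&5\\
E_8&A_2+A_1&D_6&32+1&6
\end{array}
$$
The first block is linear algebra and Witt's theorem. For $10\otimes3$, for example, one diagonalizes the Gram matrix and moves the three vectors into three orthogonal hyperbolic planes. The second block follows from the transitivity of the split groups $\Spin_8(F)$ and $\Spin_7(F)$ on spinors of a given non-zero norm (\cite{Ig70}). The third is the reduction of an element of a split Freudenthal module to the form $(a,b,\mathrm{diag}(c_1,c_2,c_3),0)$ (\cite{Kr07}).

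Two orbits remain. For $A_2$ in $F_4$, the stabilizer of $x$ contains the special unitary group of a hermitian form of rank $3$ over a quadratic \'etale algebra (\cite{Ig70}). For $2A_2$ in $E_8$, which is the only orbit of dimension $156$, it contains a form of $G_2\times G_2$. Over a totally imaginary field every quadratic form in five or more variables is isotropic. Hence both groups are then isotropic.
\end{proof}

\subsection{Unramified unitary representations}
Let $t=t_cq^\nu$. Let $\fl$ be the centralizer of $t_c$ in $\wh\fg$, and let $W_\fl$ be its Weyl group. Let $\mathbb H$ be the graded Hecke algebra of $\fl$ with equal parameters, and let $Y(\nu)$ be its irreducible spherical module with central character $\nu$. We recall three facts.

\begin{enumerate}
\item[(U1)] $L(t)$ is unitary if and only if $Y(\nu)$ is unitary (\cite{BM89,BM93}). The module $Y(\nu)$ is hermitian if and only if $-\nu\in W_\fl\nu$.
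\item[(U2)] Let $e=e(\nu)$ be a generic element of $\{y\in\fl:[\nu,y]=y\}$. Then $\nu=\nu_e+\nu'$, where $\nu'$ centralizes a triple of $e$, and this decomposition is unique up to conjugacy. As a $W_\fl$-module, $Y(\nu)$ is the space of invariants of the centralizer of $(e,\nu_e,\nu')$ in the cohomology of the Springer fiber of $e$ (\cite{KL87,BM89}; see \cite[Section 1]{Ba10}).
\item[(U3)] Suppose that $e_1\in\fl$ has solvable centralizer. If $Y(\nu)$ is unitary and contains the Springer representation attached to $e_1$ and the trivial local system, then $\|\nu\|\leq\|\nu_{e_1}\|$. This is the Dirac inequality of \cite[Section 3]{BCT12}, combined with the main theorem of \cite{Ci12}.
\end{enumerate}

In (U2), the vectors $\nu_e$ and $\nu'$ are orthogonal.

\begin{prop}\label{convex}
Let $e_1\in\fl$ be nilpotent with solvable centralizer. Assume that $\|\nu_e\|>\|\nu_{e_1}\|$ for every nilpotent $e\in\fl$ with $e\not\leq e_1$ in $\fl$. If $Y(\nu)$ is unitary and $e(\nu)\leq e_1$, then $\nu$ is a convex combination of $W_\fl$-conjugates of the points $\nu_e$ with $e\leq e_1$.
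\end{prop}

\begin{proof}
Let $C$ be the set of $\nu$ such that $Y(\nu)$ is unitary and $e(\nu)\leq e_1$. If $e\leq e_1$, the stalk at $e$ of the intersection complex of the orbit closure of $e_1$ contains the constant section. By \cite{BoM81} and (U2), $Y(\nu)$ therefore contains the Springer representation of $e_1$ for every $\nu\in C$. By (U3) and our assumption,
$$
C=\{\nu:\ Y(\nu)\text{ is unitary},\ \|\nu\|\leq\|\nu_{e_1}\|\}.
$$
This set is compact. So it suffices to show that a point $\nu=\nu_e+\nu'\in C$ with $\nu'\neq0$ is not an extreme point of its convex hull.

Put $\nu(r)=\nu_e+r\nu'$, with $r$ near $1$. The $1$-eigenspace of $\nu(r)$ contains $e$ and is contained in that of $\nu$. Hence $e(\nu(r))=e$, and $\dim Y(\nu(r))$ is constant by (U2). The decomposition attached to $-\nu$ is conjugate to $\nu_e-\nu'$. Since $-\nu\in W_\fl\nu$, uniqueness shows that $\nu'$ and $-\nu'$ are conjugate under the centralizer of the triple. Thus every $Y(\nu(r))$ is hermitian.

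Let $\varphi_r$ be the spherical functional of $\mathbb H$ at $\nu(r)$. Then $Y(\nu(r))$ is the quotient of $\mathbb H$ by the radical of the hermitian form $\varphi_r(b^*a)$. The finite-dimensional space of harmonic polynomials maps onto this quotient. On that space we have a continuous family of hermitian forms of constant rank, and hence of constant signature. So $\nu(r)\in C$ for all $r$ near $1$.
\end{proof}

\section{On Packets without Cuspidal Members}

\begin{thm}\label{upper}
If $G=F_4$, assume that $F$ is totally imaginary. Let $\pi$ be a cuspidal automorphic representation of $G(\BA)$, unramified at the finite place $v$. Then $\nu(\pi_v)\in\CP(\nu_0)$.
\end{thm}

Suppose that the $\SL_2$ of an Arthur parameter corresponds to $e\not\leq e_0$. Then the real part of \eqref{sat} has norm at least $\|\nu_e\|>\|\nu_0\|$. Hence, under the assumption of the theorem, no cuspidal representation has this Satake parameter at even one place.

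\begin{proof}
Write $\pi_v=L(t)$ with $t=t_cq^\nu$. A non-zero Fourier coefficient attached to $x$ gives $(\pi_v)_x\neq0$. By Theorem \ref{ggs} and Proposition \ref{dist},
\begin{equation}\label{big}
d(L(t))>d_0.
\end{equation}
The Dynkin diagram of $\fl$ is a proper subdiagram of the extended diagram of $\wh G$. Let $e_1\in\fl$ be regular in each simple factor, with the following exceptions:
$$
\begin{array}{c|l}
G&\text{factor of $\fl$: component of $e_1$}\\ \hline
F_4&B_3:[5,1^2],\quad C_3:[4,2],\quad B_4:[5,3,1],\quad F_4:F_4(a_3)\\
E_6&A_4:[4,1],\quad A_5:[4,2],\quad D_4:[5,3],\\
&D_5:[5,3,1^2],\quad E_6:D_4(a_1)\\
E_8&D_8:[13,3],\quad E_7:E_7(a_2),\quad E_8:E_8(a_5)
\end{array}
$$
The centralizer of $e_1$ in $\fl$ is solvable. Running through the subdiagrams, one finds $\|\nu_{e_1}\|\leq\|\nu_0\|$. The largest values of $\|\nu_{e_1}\|^2$ for proper $\fl$ are $6$ in $F_4$ and $E_6$, and $92$, $91$, $80$, $80$ for $D_8$, $D_7$, $E_7+A_1$, $E_6+A_2$ in $E_8$.

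Let $e\in\fl$ with $e\not\leq e_1$. It is distinguished in a Levi subalgebra $\fm$ of $\fl$. By the closure relations, its component in some simple factor of $\fm$ is one of the following:
\begin{align*}
F_4:&\quad B_3,\ C_3,\ B_4,\ F_4(a_2),\ F_4(a_1),\ F_4;\\
E_6:&\quad A_4,\ A_5,\ D_4,\ D_5(a_1),\ D_5,\ E_6(a_3),\ E_6(a_1),\ E_6;\\
E_8:&\quad D_8,\ E_7(a_1),\ E_7,\ E_8(b_4),\ E_8(a_4),\ E_8(a_3),\ E_8(a_2),\ E_8(a_1),\ E_8.
\end{align*}
In every case $\|\nu_e\|>\|\nu_0\|$. So Proposition \ref{convex} applies, and together with \eqref{order} it proves the theorem when $e(\nu)\leq e_1$. Assume now that $e=e(\nu)\not\leq e_1$. We may choose $\fm$ so that $\nu'$ is central in it. Then $\alpha(t)=q^{\langle\alpha,\nu_e\rangle}$ for every root $\alpha$ of $\fm$. We shall contradict \eqref{big}.

\medskip
\textbf{Case 1: $G=F_4$ or $E_6$.}
We claim that $t$ takes the value $q$ on a base of a Levi subsystem of type $B_3$ or $C_3$ in $F_4$, and of type $A_4$ or $D_4$ in $E_6$. This is clear for the regular components in the list. The orbits $F_4(a_2)$, $F_4(a_1)$ and $E_6(a_3)$ are regular in $C_3+A_1$, $B_4$ and $A_5+A_1$, so it holds for them too. For $D_5(a_1)$ the component of $\nu_e$ is $(3,2,1,1,0)$, and the coordinates $3,2,1,0$ give a subsystem $D_4$. For $E_6(a_1)$ take $\alpha_1,\alpha_3+\alpha_4,\alpha_5,\alpha_6$.

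Thus $L(t)$ is a subquotient of a representation induced from a character of the corresponding Levi subgroup. By (W1), $d(L(t))\leq30$ for $F_4$ and $d(L(t))\leq52$ for $E_6$.

\medskip
\textbf{Case 2: $G=E_8$ and $\fl$ is not of type $D_8$.}
We claim that, on some Levi subsystem $E_7$, the element $t$ agrees with $q^{\nu_{e'}}$, where $e'$ is regular or subregular in $E_7$. This is clear for the components $E_7(a_1)$, $E_7$, $E_8(a_1)$ and $E_8$. The orbits $E_8(b_4)$ and $E_8(a_3)$ meet the subalgebra $E_7+A_1$ in $E_7(a_1)+A_1$ and $E_7+A_1$. For $E_8(a_2)$ take the base $\alpha_1,\dots,\alpha_5,\alpha_6+\alpha_7,\alpha_8$. For $E_8(a_4)$ we may take $\nu_e=\rho_7+7\ve_7$. Put $\beta_j=\ve_{j+1}-\ve_j$ and
\begin{align*}
\gamma&=\tfrac12(-\ve_0+\ve_1+\ve_2-\ve_3+\ve_4-\ve_5-\ve_6+\ve_7),\\
\gamma'&=\tfrac12(\ve_0+\ve_1+\ve_2+\ve_3+\ve_4+\ve_5-\ve_6-\ve_7).
\end{align*}
The chain $\beta_1,\beta_2,\gamma,\beta_4,\beta_5,\gamma'$, with $\beta_3-\gamma$ attached to $\gamma$, is a base of type $E_7$. On it $\nu_e$ is $0$ at the branch node and $1$ elsewhere, as required.

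Hence $L(t)$ is a subquotient of a representation induced from a twist of the trivial or the minimal representation of the Levi subgroup of type $E_7$. The minimal representation has $d=34$ (see \cite{GS05}). So (W1) gives $d(L(t))\leq34+114=148$.

\medskip
\textbf{Case 3: $G=E_8$, $\fl$ is of type $D_8$, and $e$ is regular in $\fl$.}
Here $t=(-1)^\omega q^{\rho_7+7\ve_7}$ is regular, and the set $\Sigma$ of (R) is the standard base of $D_8$. Let $P=MN$ be the parabolic subgroup defined by $\omega$. Then $L(t)$ is a subquotient of $I=\Ind_P\chi$ for a character $\chi$, and $2\dim N=156$. By \eqref{big} and (W1), we have $L(t)_x\neq0$ for some $x\in\fg(F_v)$ of type $2A_2$.

The centralizer of the triple of $x$ has type $G_2\times G_2$, so it is isotropic over $F_v$. Choose a non-trivial cocharacter $\mu$ of it. After conjugation, $\mu$ is a dominant cocharacter of $T$. Let $Q$ be its parabolic subgroup, with Levi subgroup $M'$. By (W3), some irreducible subquotient $\sigma$ of $r_QL(t)$ has $\sigma_x\neq0$. By the geometric lemma for $r_QI$, it is a subquotient of a representation of $M'$ induced from a character of $M'\cap wPw^{-1}$, for some $w\in W$. The characters in its Jacquet module are of the form $yt$, with $y\in W_{M'}wW_M$.

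Such a character also occurs in the Jacquet module of $L(t)$. By (R), $y\Sigma$ consists of positive roots. Thus $y^{-1}\mu$ is non-zero and dominant for $D_8$, so its $\ve_7$-coordinate is positive. Therefore
$$
\langle w\omega,\mu\rangle=\langle y\omega,\mu\rangle>0.
$$
On the other hand, (W2) for $M'$ gives an element $x'\in w\fn$ of type $2A_2$ that is fixed by $\mu$. The orbit $2A_2$ is even, with dominant neutral element $2\omega$, and it meets $\fn$ in a single geometric $P$-orbit. Hence $[x',z]\in2w\omega+w\fn$ for some $z$. Pairing with $\mu$ by the Killing form gives $\langle w\omega,\mu\rangle=0$. This is a contradiction.
\end{proof}

The nilpotent orbit $D_7$ of $E_8$ has $\nu_e=\rho_7$. Its reductive centralizer is $\SL_2$, with coroot $\omega$. So the Satake parameters of the packets of type $D_7$ have the form $a^\omega q^{\rho_7}$ with $a\in\BC^\times$.

\begin{thm}\label{noD7}
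Assume that $F$ is totally imaginary and $G=E_8$. No cuspidal automorphic representation of $G(\BA)$ has a local component of the form $L(a^\omega q^{\rho_7})$.
\end{thm}

\begin{proof}
Such a component has $d\leq156$ by (W1). This contradicts Theorem \ref{ggs} and the last assertion of Proposition \ref{dist}.
\end{proof}

\section{On Endoscopic Transfer}

Since $G$ is split and $\wh G$ is simply connected, all endoscopic data of $G$, local or global, are split. The elliptic ones are given by the elements $s\in\wh T$ with semisimple centralizer $\wh H$, up to $W$ and the center. Fix one, and let $H$ be the split group dual to $\wh H$. Let $\Out$ be the group of outer automorphisms of the datum. It is induced by conjugation in $\wh G$, and it is trivial for $F_4$ and $E_8$.

Every test function $f_v$ on $G(F_v)$ has a transfer $f_v^H$, whose stable orbital integrals are $\Out$-invariant (\cite{Sh82,Wa97,Ng10}). If $f_v$ is spherical, we may take for $f_v^H$ the spherical function with the same Satake transform, at every finite place (\cite{Ha95,LMW18}). The same holds for spherical functions at archimedean places, with suitably normalized transfer factors. This follows from the character identities of \cite{Sh82}, since an unramified tempered packet consists of one spherical principal series.

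Let $u$ be a finite place. Call $\phi\in C_c^\infty(H(F_u))$ \emph{adapted} if it is supported on the strongly $G$-regular elliptic elements, and its orbital integrals are constant on stable classes and $\Out$-invariant. By the inversion formula for transfer factors (\cite[Section 2]{Ar96}), an adapted $\phi$ is the transfer of a function $f_u$ that is supported on the strongly regular elliptic elements and has zero transfer to all other elliptic endoscopic data. We say that $f_u$ is \emph{attached} to $\phi$.

\begin{prop}\label{TF}
Let $S$ be a finite set of places containing the archimedean ones and two finite places $u_1,u_2$. Let $f_S=\otimes_{v\in S}f_v$, where $f_{u_i}$ is attached to an adapted function $f^H_{u_i}$, and where $f_S$ and $f_S^H$ are $K$-finite. Let $c=(c_v)_{v\notin S}$ be a family of semisimple classes of $\wh G$, at least one of which is regular. Then
\begin{equation}\label{tf}
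\sum_\pi m(\pi)\tr\pi_S(f_S)=\iota\sum_{\pi'}m(\pi')\tr\pi'_S(f_S^H),
\end{equation}
with a constant $\iota>0$. Here $\pi$ and $\pi'$ run over the discrete automorphic representations of $G$ and $H$ that are unramified outside $S$, with Satake parameters in the classes $c_v$, and $m$ denotes the discrete multiplicity.
\end{prop}

\begin{proof}
Let $f=f_Sf^S$ with $f^S$ spherical. Both $f$ and $f^H$ are supported on the regular elliptic set at two places. By the simple trace formula (\cite[Section 7]{Ar88}), the discrete parts $I^G_{\rm disc}(f)$ and $I^H_{\rm disc}(f^H)$ equal the strongly regular elliptic parts of the geometric sides.

We stabilize these parts (\cite[Section 6.4]{KS99}). For $G$, only the term of $H$ survives, by the choice of $f_{u_1}$. For $H$, only the stable term survives. Indeed, a proper endoscopic datum of $H$ remains proper at $u_1$, and the unstable orbital integrals of $f^H_{u_1}$ vanish. Hence $I^G_{\rm disc}(f)=\iota I^H_{\rm disc}(f^H)$.

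The spectral expansions of both sides converge absolutely (\cite{Mul89}). As functionals of $f^S$, they are therefore finite atomic measures on a compact space of families of hermitian classes. On this space the Satake transforms form a self-adjoint algebra that separates points. By the Stone--Weierstrass theorem, the two measures have the same mass at $c$.

A proper Levi subgroup contributes to $I_{\rm disc}$ only through representations fixed by a non-trivial element of its relative Weyl group. Their Satake parameters are nowhere regular. So only the discrete spectra contribute to the mass at $c$.
\end{proof}

We shall also use the following consequence of Harish-Chandra's local character expansion (see \cite{Cl91}).

\begin{enumerate}
\item[(D)] Let $\delta$ be a square-integrable representation of a semisimple $p$-adic group. For small regular $X$, the value $\Theta_\delta(\exp X)$ is a non-zero constant, proportional to the formal degree, plus homogeneous terms of negative degree in $X$.
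\end{enumerate}

\section{On Cuspidal Members for $F_4$ and $E_6$}

In this section $G$ is $F_4$ or $E_6$, and $F$ is arbitrary. Take $s$ of order $3$, with $\wh H$ of type $A_2+\tilde A_2$ or $3A_2$. The regular nilpotent elements of $\wh H$ are conjugate to $e_0$. We may thus take $\nu_0$ to be the half-sum $\rho_H$ for $\wh H$.

Let $E/F$ be a cyclic cubic extension, and fix an isomorphism $\xi:\mathrm{Gal}(E/F)\to\langle s\rangle$. Since $s$ is central in $\wh H$, it defines an automorphic character $\chi$ of $H(\BA)$, with Satake parameters
$$
c_v=\xi(\mathrm{Fr}_v)\,q_v^{\nu_0}.
$$
If $v$ is inert in $E$, then $c_v$ is regular, and its set $\Sigma$ in (R) is the base of $\wh H$.

\begin{thm}\label{liftE6}
Let $v_0$ be a finite place unramified in $E$. There is a cuspidal automorphic representation $\pi$ of $G(\BA)$ with $\pi_v=L(c_v)$ for $v=v_0$ and for almost all $v$.
\end{thm}

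Cuspidality will be forced at one inert place.

\begin{lem}\label{local}
Let $u$ be a finite place inert in $E$. There is a test function $f_u$ with $\chi_u(f_u^H)\neq0$, such that every irreducible $\sigma$ with $\tr\sigma(f_u)\neq0$ has unitary supercuspidal support.
\end{lem}

\begin{proof}
Put $t=c_u$. The character of $\chi_u\St_H$ is stable. By \cite{Ar96}, its transfer $\Theta$ is a finite linear combination of irreducible tempered characters of $G(F_u)$.

Transfer commutes with Jacquet modules (\cite{Hi04}). Precisely, for a standard Levi subgroup $M$, the virtual character $r_M\Theta$ is a sum over $w\in W_M\backslash W/W_H$. The term of $w$ is a non-zero multiple of the transfer to $M$ of a Jacquet module of $\chi_u\St_H$, from the endoscopic group with dual $Z_{\wh M}(ws)$.

If $M\neq G$, then $\wh M$ has only classical factors, so $3$ is a good prime for it. Hence $Z_{\wh M}(ws)$ is a Levi subgroup of $\wh M$, and the transfer is parabolic induction. So all constituents of $r_M\Theta$ have supercuspidal support in $Wt$. For $M=T$, the characters that occur are exactly the $wt$ with $w\Sigma<0$. By (R), we get
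$$
\Theta=b\,\Theta_\delta+\Theta_1,\qquad b\neq0,
$$
where $\delta$ is the square-integrable constituent of the principal series of $t$, and the constituents of $\Theta_1$ have other supercuspidal supports. Moreover, $r_M\Theta_1=0$ for all $M\neq G$.

The last property shows that the Aubert involution (\cite{Au95}) fixes $\Theta_1$ up to sign. So each constituent of $\Theta_1$ is tempered and has tempered Aubert dual. The exponents of the dual along a parabolic subgroup are those of the original representation along the opposite one. By Casselman's criterion, the real parts of the exponents lie in two opposite pointed cones, and thus vanish. Hence the constituents of $\Theta_1$ have unitary supercuspidal support.

Next, $\Theta_1$ is not zero on the elliptic set. The unramified Coxeter torus of $G$ does not come from $H$, because $W_H$ has no element of order $12$. So $\Theta$ vanishes on this torus, whereas $\Theta_\delta$ does not, by (D).

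By \cite{Ka86} there is an $f_u$ whose regular orbital integrals equal $\overline{\Theta}_1$ on the elliptic set and vanish elsewhere. Then $\tr\sigma(f_u)$ is the elliptic pairing $\langle\Theta_\sigma,\Theta_1\rangle$. Irreducible representations with different supercuspidal supports are orthogonal for this pairing (\cite{SS97}). This proves the second assertion, and it gives $\Theta(f_u)=\langle\Theta_1,\Theta_1\rangle>0$. Finally, $\Theta(f_u)=\chi_u(f_u^H)$, since $H$ has even rank and so the character of $\St_H$ is $1$ on the elliptic set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liftE6}]
Choose three inert places $u,u_1,u_2$ different from $v_0$. Let $S$ consist of these, the archimedean places, and the places ramified in $E$. We first determine the right side of \eqref{tf}.

A representation $\pi'$ that occurs there has $\|\nu(\pi'_v)\|=\|\rho_H\|$ for $v\notin S$. For $\SL_3(F_v)$, the real part of a non-trivial unramified unitary representation is shorter than that of the trivial one. So $\pi'_v$ is a character, and by strong approximation so is $\pi'$. It corresponds to a homomorphism from the Weil group to the center of $\wh H$. This homomorphism is trivial at almost all places split in $E$, so it factors through $\mathrm{Gal}(E/F)$. Thus the $\pi'$ form a finite $\Out$-stable set $X$ of characters, of multiplicity one. Its members have distinct components at each inert place.

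Distinct characters of $H(F_{u_i})$ are linearly independent on the elliptic set, by the orthogonality of the twists of $\St_H$. We can therefore choose adapted functions at $u_1$ and $u_2$ on which the members of $\Out\cdot\chi$ take the value $1$ and the other members of $X$ vanish. Since transfers are $\Out$-invariant, the right side of \eqref{tf} is then a non-zero multiple of
$$
\prod_{v\in S\smallsetminus\{u_1,u_2\}}\chi_v(f_v^H).
$$
We make each factor non-zero. At $u$ we use Lemma \ref{local}. At an archimedean place $\chi_v=1$, and we use a spherical function. At a ramified place, the Jacquet module of the transfer of $\chi_v$ is, as in the lemma, a combination of distinct characters with non-zero coefficients. So this transfer is non-zero.

Hence there is a discrete $\pi$ with Satake parameters $c_v$ outside $S$ and with $\tr\pi_u(f_u)\neq0$. Suppose that $\pi$ is not cuspidal. Then it embeds in a representation induced from a unitary cuspidal representation of a proper Levi subgroup, twisted by a non-zero real exponent (\cite[I.4.11]{MW95}). The supercuspidal support of $\pi_u$ is then not unitary, contrary to Lemma \ref{local}.
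\end{proof}

\section{On Cuspidal Members for $E_8$}

In this section $G=E_8$ and $s=(-1)^\omega$. Then $H$ is the split half-spin group $\Spin_{16}/\mu_2$, and the center of $\wh H$ is $\{1,s\}$.

Let $\tau$ be a cuspidal automorphic representation of $\PGL_2(\BA)$, with Satake parameters $\{a_v,a_v^{-1}\}$. Put
$$
c_v=a_v^\omega q_v^{\rho_7}.
$$
By \cite{GJ78}, we have $q_v^{-1/4}<|a_v|<q_v^{1/4}$. Thus $c_v$ is regular unless $a_v=\pm1$. In particular it is regular for infinitely many $v$.

\begin{thm}\label{liftE8}
Let $u$ be a real place of $F$, and let $S_0$ be a finite set of at least two finite places. Assume that $\tau_u$ is the discrete series of weight $k\geq26$, that $\tau_v$ is a twist of the Steinberg representation for $v\in S_0$, and that $\tau_v$ is spherical at all other places. Then there is a cuspidal automorphic representation $\pi$ of $G(\BA)$ with $\pi_v=L(c_v)$ for all finite $v\notin S_0$, and with $\pi_u$ in the discrete series.
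\end{thm}

\begin{proof}
Let $S$ be the union of $S_0$ and the archimedean places. We show that, for suitable test functions, the terms on the right side of \eqref{tf} are non-negative multiples of one non-zero number, and are not all zero.

\medskip
\textbf{Step 1: one representation of $H$.}
Let $M$ be the Levi subgroup of $H$ with roots $\pm\ve_7\pm\ve_0$. Pull $\tau\otimes\tau$ back from its adjoint group $\PGL_2\times\PGL_2$. Form the Eisenstein series on $H$ with parameter $\sum_{j=1}^6\lambda_j\ve_j$, for the parabolic subgroup that makes $\rho_7$ dominant.

Near $\rho_7$ the local intertwining operators converge. The poles of the constant term come from $\zeta_F(\lambda_{j+1}-\lambda_j)$, for $1\leq j\leq5$, and from $L(\lambda_1,\tau\times\tau)$. These are six simple poles, one for each simple relative root. Only the longest Weyl element has all six. So the iterated residue is non-zero and has the single exponent $-\rho_7$. It is square-integrable by \cite[I.4.11]{MW95}.

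We obtain a discrete representation $\pi'_0$ of $H(\BA)$ with trivial central character. It is spherical outside $S_0\cup\{u\}$ and has Satake parameters $c_v$.

\medskip
\textbf{Step 2: the other representations of $H$.}
Let $\pi'$ occur on the right side of \eqref{tf}, and assume that its central character is trivial. Let $\pi''$ be a discrete automorphic constituent of its restriction to $\Spin_{16}(\BA)$. Then $\pi''$ also occurs in the restriction of a discrete representation $\Pi$ of the split group $\SO_{16}(\BA)$ (compare \cite{LS19}). Indeed, let $J$ be the product of $\SO_{16}(F)$ and the image of $\Spin_{16}(\BA)$. It is closed, normal and cocompact. An element of $F$ that is locally everywhere a square is a square, so
$$
\SO_{16}(F)\backslash J=\Spin_{16}(F)\mu_2(\BA)\backslash\Spin_{16}(\BA),
$$
where $\mu_2$ is now the kernel of $\Spin_{16}\to\SO_{16}$. One obtains $\Pi$ by induction from $J$.

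Let $\psi'$ be the Arthur parameter of $\Pi$ (\cite[Theorem 1.5.2]{Ar13}), and let $e$ be the nilpotent element of its $\SL_2$. At almost all places, the Jacquet--Shalika bound gives
$$
0\leq\|\nu(\Pi_v)\|^2-\|\nu_e\|^2<2 .
$$
The shape of $c_v$ gives $91\leq\|\nu(\Pi_v)\|^2<92$. For the partitions $[15,1]$, $[13,3]$ and $[13,1^3]$, the values of $\|\nu_e\|^2$ are $140$, $92$ and $91$. For all other orthogonal partitions of $16$ they are at most $60$. Hence $\psi'=(\eta,13)\boxplus\phi'$, where $\eta^2=1$ and $\phi'$ is generic of dimension $3$. After twisting $\Pi$ by $\eta$ composed with the spinor norm, we have $\eta=1$.

The Satake parameter of $\phi'_v$ then has the form $\{b^2,1,b^{-2}\}$ with $q^{-1/4}<|b|<q^{1/4}$. For a suitable sign of $b$, that of $\pi'_v$ is $b^\omega q^{\rho_7}$. It is conjugate to $c_v$ in $\wh G$. Compare the eigenvalues of these two elements on $\wh\fg$, after removing those on the centralizer of $\omega$, which are common to both. The two largest in absolute value are $b^{\pm1}q^{21/2}$ and $a_v^{\pm1}q^{21/2}$ respectively. So $b=a_v^{\pm1}$. By strong multiplicity one,
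$$
\psi'=(1,13)\boxplus(\Ad\,\tau,1).
$$
This has two local consequences.

\begin{enumerate}
\item[(a)] For $v\in S_0$, we have $\psi'_v=(S_1\otimes S_{13})\oplus(S_3\otimes S_1)$, where $S_n$ is the $n$-dimensional irreducible representation of $\SL_2$. This parameter is elementary in the sense of M{\oe}glin, and its component group modulo the center is trivial. By \cite{Mo06,Xu17}, the packet has one member, up to the outer automorphism. It is obtained from a square-integrable representation $\delta_v$ by a generalized Aubert involution. In particular, its character is $\pm\Theta_{\delta_v}$ on the elliptic set.
\item[(b)] The packet at $u$ is an Adams--Johnson packet (\cite{AMR18}), with infinitesimal character $\lambda=\rho_7+(k-1)\ve_7$. Its members are modules $A_\fq$ whose Levi subgroup is $\SO(2)\times\SO(6,8)$ or $\SO(8,6)\times\SO(2)$. By \cite{VZ84}, the cohomology of such a module is that of $\SO(14)/(\SO(6)\times\SO(8))$, shifted by $8$. So it has positive Euler characteristic.
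\end{enumerate}

For every $v$, the restrictions of $\pi'_v$ and of $\Pi_v$ to $\Spin_{16}(F_v)$ are finite sums of conjugates of $\pi''_v$ under the adjoint group.

\medskip
\textbf{Step 3: the test functions.}
Let $v\in S_0$. Identify small neighborhoods of $1$ in $\Spin_{16}(F_v)$, $\SO_{16}(F_v)$ and $H(F_v)$. Average the character in (a) over stable classes and over the outer automorphism. By (D), the result is not identically zero on the elliptic elements near $1$. So there is an adapted function, supported near $1$ and with orbital integrals invariant under the outer automorphism, on which this character takes the value $1$. We may arrange that its translate by the non-trivial central element of $H(F_v)$ is also adapted. Let $f_v^H$ be the sum of the two, and let $f_v$ be attached to it.

Then $\tr\pi'_v(f_v^H)=0$ if $\pi'_v$ has non-trivial central character. Conjugation by the adjoint group preserves stable classes, so $\tr\pi'_v(f^H_v)>0$ for every $\pi'$ of Step 2.

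At an archimedean place $v\neq u$, take a spherical function $f_v=g*g^*$ with $\tr\pi'_{0,v}(f_v^H)>0$. Then $\tr\pi'_v(f_v^H)\geq0$ for all unitary $\pi'_v$, and the trace vanishes unless $\pi'_v$ is spherical.

At $u$, identify the compact roots of $G(\BR)$ with the subsystem $D_8$. We have
$$
\lambda=\rho+m\omega,\qquad m=(k-24)/2\in\mathbb Z_{>0}.
$$
Let $\sigma$ be the discrete series of $G(\BR)$ with Harish-Chandra parameter $\lambda$, and let $f_u$ be a pseudo-coefficient of $\sigma$ (\cite{CD90}). By \cite{Sh82}, the stable tempered characters of $H(\BR)$ that do not vanish on $f_u^H$ are exactly the discrete ones with infinitesimal character in $W\lambda$. So we may take $f_u^H$ to be a linear combination, with non-zero coefficients, of the Euler--Poincar\'e functions for these infinitesimal characters. We define these functions using the identity component of a maximal compact subgroup. Let $\epsilon\neq0$ be the coefficient belonging to $\lambda$. By (b), $\epsilon^{-1}\tr\pi'_u(f_u^H)>0$ for every $\pi'$ of Step 2.

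\medskip
\textbf{Step 4: conclusion.}
If $\pi'$ gives a non-zero term in \eqref{tf}, then its central character is trivial at every place other than $u$. Since it is trivial on the rational points of the center $\mu_2$, it is trivial at $u$ too. So Step 2 applies, and the term is a positive multiple of $\epsilon$. The term of $\pi'_0$ is non-zero. Hence there is a discrete $\pi$ with Satake parameters $c_v$ outside $S$ and with $\tr\pi_u(f_u)\neq0$.

The representation $\pi_u$ is unitary, with infinitesimal character $\rho+m\omega$. By \cite{SR99}, it is a module $A_\fq$. The discrete series in the expansion of $A_\fq$ in standard modules are those attached to the Borel subalgebras of $\fq$ that contain a compact Cartan subalgebra (\cite{AJ87}). Thus we may assume that $\fq$ contains the Borel subalgebra defined by $\lambda$. The roots of its Levi factor are orthogonal to $m\omega\neq0$. So they lie in $D_7$, and are compact. It follows that $\pi_u=\sigma$.

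A discrete automorphic representation with a tempered local component is cuspidal (\cite{Wal84}, \cite[Proposition 4.10]{Cl93}). This proves the theorem.
\end{proof}

\section{On the Generalized Ramanujan Problem}

Let $\pi_v$ be unramified, with real part $\nu$, and let $\Lambda_i$ be the fundamental weights of $\wh G$. By Macdonald's formula for the spherical function,
\begin{equation}\label{gauge}
\theta(\pi_v)=\max_\alpha\langle\alpha,\nu\rangle,\qquad
1-\frac2{p(\pi_v)}=\max_{i,\,w\in W}\frac{\langle w\Lambda_i,\nu\rangle}{\langle\Lambda_i,\rho\rangle}.
\end{equation}
Both right sides are convex, $W$-invariant functions of $\nu$. For dominant $\nu_0$ we have
$$
\begin{array}{c|c|c}
G&\langle\Lambda_i,\nu_0\rangle&\langle\Lambda_i,\rho\rangle\\ \hline
F_4&3,6,4,2&11,21,15,8\\
E_6&2,3,4,6,4,2&8,11,15,21,15,8\\
E_8&18,26,35,52,42,32,22,11&46,68,91,135,110,84,57,29
\end{array}
$$
The highest root is $\Lambda_1$, $\Lambda_2$ and $\Lambda_8$ respectively. The largest ratios are $2/7$, $2/7$ and $9/23$.

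\begin{thm}\label{mainE8}
Let $G$ be the split group $E_8$ over a number field $F$, and let $v$ be a finite place. Every cuspidal automorphic representation $\pi$ of $G(\BA)$ that is unramified at $v$ satisfies
$$
\theta(\pi_v)\leq11,\qquad p(\pi_v)\leq\frac{23}7.
$$
If $F$ has a real place, there is a cuspidal $\pi$ for which both equalities hold at $v$ and at almost all other places.
\end{thm}

\begin{proof}
The inequalities follow from Theorem \ref{upper} and \eqref{gauge}.

Let $u$ be a real place, and let $S_0$ consist of two finite places other than $v$. A representation $\tau$ as in Theorem \ref{liftE8} exists for every large even $k$. To see this, apply the trace formula for $\PGL_2$ with pseudo-coefficients at $S_0\cup\{u\}$, and with fixed spherical functions elsewhere that do not vanish at $1$. The identity term grows linearly in $k$, while the finitely many elliptic terms stay bounded.

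The resulting $\pi$ has real part $\rho_7+y\ve_7$, with $y\in\BR$, at each finite place outside $S_0$. The root $\ve_5+\ve_6$ takes the value $11$ on it. The weight $\ve_3+\ve_4+\ve_5+\ve_6\in W\Lambda_1$ takes the value $18$. So both bounds are attained.
\end{proof}

\begin{thm}\label{mainE6}
Let $G$ be the split adjoint group $E_6$ over any number field, or the split group $F_4$ over a totally imaginary number field. Let $v$ be a finite place.
\begin{enumerate}
\item The convex hull of the real parts $\nu(\pi_v)$, for $\pi$ cuspidal and unramified at $v$, is exactly $\CP(\nu_0)$.
\item Let $f\geq0$ be a spherical Hecke function on $G(F_v)$, with Satake transform $\wh f$. The norm of $f$ on $L^2_{\rm cusp}(G(F)\backslash G(\BA))$ is $\wh f(q_v^{\nu_0})$, and this number is an eigenvalue.
\item The maxima of $\theta(\pi_v)$ and $p(\pi_v)$ on the cuspidal spectrum are $3$ and $14/5$.
\end{enumerate}
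\end{thm}

\begin{proof}
Choose a cyclic cubic extension of $F$ in which $v$ splits. Theorem \ref{liftE6} gives a cuspidal $\pi$ with $\pi_v=L(q_v^{\nu_0})$. Together with Theorem \ref{upper} this proves (1), and (3) follows from \eqref{gauge}.

If $f\geq0$, then $\wh f$ is a linear combination of characters of $\wh T$ with non-negative coefficients. So $|\wh f(t_cq^\nu)|\leq\wh f(q^\nu)$, and the right side is a convex, $W$-invariant function of $\nu$. Thus (2) follows from (1) and the existence of $\pi$.
\end{proof}

\end{document}
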